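\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,amscd}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\mathbf{b}}

\title{Gelfand--Tsetlin twists of integral Stokes matrices\\ and the transitivity conjecture for $K_0(\PP^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

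\begin{document}
\maketitle

\begin{abstract}
Gorodentsev conjectured in 1994 that mutations, changes of sign and isometries act transitively on the exceptional bases of $K_0(\PP^n)$. This is known for $n\le 3$. We prove that for every $n\ge4$ there are infinitely many orbits. We first construct new bases from arithmetic values of the higher rank analogues of Jimbo's parameter for Painlev\'e VI. We then separate their orbits using total positivity and Dehornoy's ordering of the braid group. The same argument shows that the finiteness theorem of Fan and Whang for integral Stokes matrices of rank four fails in every higher rank.
\end{abstract}

\section{Introduction}

Let $L$ be a free abelian group of rank $r\ge2$ with an integral bilinear form $\chi$, not assumed symmetric. A basis $\be=(e_1,\dots,e_r)$ of $L$ is \emph{exceptional}, or semiorthonormal, if its Gram matrix $S=(\chi(e_i,e_j))$ is upper triangular with ones on the diagonal. The braid group $B_r$ acts on such bases by the \emph{mutations}
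\begin{equation}\label{mut}
\sigma_i:\ (\dots,e_i,e_{i+1},\dots)\longmapsto\big(\dots,e_{i+1},\ \chi(e_i,e_{i+1})e_{i+1}-e_i,\dots\big),\qquad 1\le i<r.
\end{equation}
One may also change the signs of some basis vectors, or apply an isometry of $(L,\chi)$. We call two exceptional bases \emph{equivalent} if they are related by these three operations. The equivalence classes are in bijection with the orbits of the corresponding Gram matrices under $\{\pm1\}^r\rtimes B_r$.

The polynomial $\det(xS-S^T)$ depends only on $L$. Prescribing it gives a system of Diophantine equations for $S$. For $r=3$ and the polynomial $(x-1)^3$, this is Markov's equation $a^2+b^2+c^2=abc$.

These equations arise in two subjects. In algebraic geometry, a full exceptional collection on a variety $X$ gives an exceptional basis of $K_0(X)$ for the Euler form. In the theory of isomonodromic deformations, $S$ is a Stokes matrix, and \eqref{mut} describes the analytic continuation of solutions. The classification of integral Stokes matrices up to mutation is the basis of the programme of Cecotti and Vafa \cite{CV}, and Dubrovin's conjecture \cite{Dub} relates the two subjects.

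Bondal and Polishchuk \cite{BP} conjectured that mutations and shifts act transitively on full exceptional collections. The arithmetic form of this conjecture for projective spaces is the following, see \cite{Gor} and the survey \cite{GK}.

\begin{conj}[Gorodentsev]\label{conj}
Any two exceptional bases of $K_0(\PP^n)$ are equivalent.
\end{conj}

For $n=2$ this follows from Markov's theorem, see Rudakov \cite{Rud}, and for $n=3$ it was proved by Nogin \cite{Nog}. Krah \cite{Kra} proved the analogous statement for rational surfaces. Fan and Whang \cite{FW} proved that integral Stokes matrices of rank four, with a prescribed polynomial of nonzero discriminant, form finitely many braid orbits. In the other direction, Chang, Haiden and Schroll \cite{CHS} disproved the categorical conjecture for certain Fukaya categories of surfaces. To our knowledge, Conjecture \ref{conj} has remained open for $n\ge4$, and so has the finiteness question in rank $r\ge5$. In this paper we answer both.

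\begin{theorem}\label{thm:Pn}
For every $n\ge4$, the lattice $K_0(\PP^n)$ has infinitely many equivalence classes of exceptional bases. Thus Conjecture \ref{conj} holds if and only if $n\le3$.

Moreover, infinitely many classes contain a basis which, together with all its mutations, has positive ranks and strictly increasing slopes.
\end{theorem}

\begin{theorem}\label{thm:disc}
For every $r\ge5$ there are infinitely many polynomials $P$ of nonzero discriminant for which the integral unipotent upper triangular $r\times r$ matrices with $\det(xS-S^T)=P(x)$ form infinitely many orbits under $\{\pm1\}^r\rtimes B_r$.
\end{theorem}

\subsection{A general theorem for convex bases}

Define the Serre operator $\kappa$ of $L$ by $\chi(v,w)=\chi(w,\kappa v)$, and put
\begin{equation}\label{M}
M=(-1)^{r-1}\kappa^{-1}.
\end{equation}
The \emph{helix} of an exceptional basis $\be$ is the sequence $(e_i)_{i\in\Z}$ determined by $e_{i+r}=Me_i$. For the basis $(\OO,\dots,\OO(n))$ of $K_0(\PP^n)$, it is the sequence of all line bundles.

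\begin{definition}
A sequence $(v_i)_{i\in\Z}$ in a real vector space of dimension $r$ is \emph{convex} if the products $v_{i_1}\wedge\dots\wedge v_{i_r}$, $i_1<\dots<i_r$, are nonzero and are positive multiples of one another. An exceptional basis is \emph{convex} if its helix is convex in $L\otimes\R$.
\end{definition}

Both theorems above follow from the next one, which is proved in Section \ref{sec:proof}.

\begin{theorem}\label{mainthm}
Suppose that $L$ has rank $r\ge5$ and admits a convex exceptional basis. Let $\mathcal N(H)$ be the number of equivalence classes containing a convex basis whose Gram matrix has all entries at most $H$ in absolute value. Then there is $c>0$ such that for all large $H$,
\[
\mathcal N(H)\ge c\,(\log H)^{\delta_r},\qquad
\delta_r=\sum_{k=4}^{r-1}\Big(\Big\lfloor\frac k2\Big\rfloor-\Big\lfloor\frac k6\Big\rfloor-1\Big)\ \ge\ r-4.
\]
\end{theorem}

The theorem also applies to $K_0$ of a smooth quadric of odd dimension at least five, see Example \ref{ex:quadric}.

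\begin{example}\label{ex:P4}
A second class for $\PP^4$ can be checked by hand. Let
\[
U=\begin{pmatrix}4&9&12&10\\-16&-34&-45&-38\\20&42&56&49\\-7&-15&-21&-21\end{pmatrix},\qquad
S'=\begin{pmatrix}1&5&15&35&-15\\0&1&5&15&-5\\0&0&1&5&0\\0&0&0&1&0\\0&0&0&0&1\end{pmatrix}.
\]
The upper left $4\times4$ block $S_4$ of $S'$ is the Gram matrix of $(\OO,\dots,\OO(3))$, and $U^TS_4U=S_4$. Let $v_1,\dots,v_4$ be the combinations of $\OO,\dots,\OO(3)$ given by the columns of $U$. Then $(v_1,\dots,v_4,\OO(4))$ is an exceptional basis of $K_0(\PP^4)$ with Gram matrix $S'$. By Proposition \ref{prop:inv} and Example \ref{ex:p}, every basis equivalent to the standard one satisfies $|\chi(e_4,e_5)|\ge2$, whereas $S'_{45}=0$. The convex bases counted in Theorem \ref{mainthm} pass this test, so a finer argument is needed to separate them.
\end{example}

\begin{remark}
Our results concern lattices. We do not claim that the new bases come from exceptional collections, and we do not decide the categorical conjecture for $\PP^n$. If that conjecture holds for some $n\ge4$, then exactly one of the infinitely many classes contains a basis coming from a full exceptional collection.
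\end{remark}

\subsection{Jimbo's parameter and integral twists}

The construction comes from the interpretation of Jimbo's formula \cite{Jim} given by Wang, Xie and Xu \cite{WXX}, which builds on \cite{Xu,TX}. A generic Painlev\'e VI transcendent behaves like $Jx^{1-\sigma}$ at $x=0$. In \cite{WXX} it is attached to a $3\times3$ system with an irregular singularity. There $\sigma$ becomes the difference of the eigenvalues of an upper left $2\times2$ block. The Stokes entry in position $(2,3)$ is a sum of two terms, one for each eigenvalue, and $J$ controls their ratio.

In rank $r$ the same description involves all the upper left blocks. Their spectra generalize $\sigma$, and their centralizers move the parameters that generalize $J$. These motions are the Gelfand--Tsetlin flows, see \cite{GS,AM}.

For an exceptional basis, the $k$-th block is the sublattice $L_k$ spanned by $e_1,\dots,e_k$. The corresponding flow applies an isometry of $L_k\otimes\R$ to these $k$ vectors and keeps the other vectors. We call this a \emph{twist}. In the convex case it has $\lfloor k/2\rfloor$ parameters. The braid group provides one direction among them, namely the powers of the operator $M_k$ attached to $L_k$ by \eqref{M}. For $k\le3$ there is no other direction. For $k\ge4$, Dirichlet's unit theorem gives integral twists in new directions, which explains why the behaviour changes at $r=5$. The proof follows the diagram
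\[
\begin{CD}
\big\{\text{units of the rings }\Z[M_k]\big\} @>\text{Lemma \ref{lem:units}}>> \big\{\text{isometries of the lattices }L_k\big\}\\
@. @VV\text{Proposition \ref{prop:inv}}V\\
\big\{\text{equivalence classes}\big\} @<\text{Proposition \ref{prop:fibres}}<< \big\{\text{convex bases of }L\big\}
\end{CD}
\]

The main work is the last arrow, since we must exclude that a complicated braid undoes a twist. Convexity shows that each mutation moves a basis vector in a direction lying in a fixed cone. Dehornoy's theorem lets us write any braid so that these moves do not cancel.

The positivity we use has precedents. Bondal and Polishchuk \cite{BP} showed that mutations preserve geometric helices. Fraser \cite{Fra} constructed a braid group action compatible with the cluster structure of Grassmannians, and Chekhov and Shapiro \cite{CS} gave cluster coordinates on Stokes matrices. The principle that positivity singles out connected components is familiar from \cite{FG}. We prove the statements of this kind that we need. The only results quoted in the proof of Theorem \ref{mainthm} are Fekete's lemma, Dehornoy's theorem and Dirichlet's unit theorem.

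\vspace{3mm}
Section \ref{sec:twists} recalls helices and defines the twists. Section \ref{sec:convex} shows that twists and mutations preserve convexity, and gives examples. Section \ref{sec:proof} separates the orbits and proves the three theorems.

\section{Exceptional bases and Gelfand--Tsetlin twists}\label{sec:twists}

\subsection{Mutations and helices}

Let $V$ be a real vector space of dimension $r\ge2$ with a bilinear form $\chi$ admitting an exceptional basis. Mutations, helices and convexity are defined for $V$ as for $L$. In an exceptional basis we have $\kappa=S^{-1}S^T$, so $\det M=1$. The definition of $\kappa$ shows that $M$ is an isometry and commutes with every isometry.

Isometries commute with mutations and with sign changes, and mutations normalize the group of sign changes. Hence two exceptional bases $\bx,\bx'$ of $L$ are equivalent if and only if, for some isometry $h$ of $L$, the basis $h\bx'$ agrees up to signs with an element of $B_r\bx$. We regard $B_k$ as the subgroup of $B_r$ generated by $\sigma_1,\dots,\sigma_{k-1}$. The following fact is standard.

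\begin{lemma}\label{lem:window}
Any $r$ consecutive terms of the helix of $\be$ form an exceptional basis in $B_r\be$. In particular, $M$ and $M^{-1}$ preserve every braid orbit.
\end{lemma}

\begin{proof}
Apply $\sigma_1,\sigma_2,\dots,\sigma_{r-1}$ in this order. The result is $(e_2,\dots,e_r,(-1)^{r-1}v)$, where $v-e_1$ lies in the span of $e_2,\dots,e_r$. Thus $\chi(v,e_1)=1$, and $\chi(v,e_j)=0$ for $j\ge2$. The vector $\kappa^{-1}e_1$ satisfies the same equations, because $\chi(\kappa^{-1}e_1,w)=\chi(w,e_1)$. So $v=\kappa^{-1}e_1$, and this braid shifts every helix by one step. Its powers give all the shifts.
\end{proof}

\subsection{Twists}

\begin{definition}
Let $W$ be the span of consecutive vectors $e_p,\dots,e_q$ of an exceptional basis $\be$, and let $g$ be an isometry of $(W,\chi)$. The \emph{twist} of $\be$ by $g$ is
\[
(e_1,\dots,e_{p-1},\ ge_p,\dots,ge_q,\ e_{q+1},\dots,e_r).
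\]
The twist is \emph{continuous} if $g=\exp X$ for an endomorphism $X$ of $W$ that is skew, that is, $\chi(Xv,w)+\chi(v,Xw)=0$.
\end{definition}

A twist is again an exceptional basis, since the vanishing conditions between the moved vectors and the others depend only on $W$. A continuous twist is joined to $\be$ by the path of twists by $\exp(tX)$, $0\le t\le1$. If $\be$ is a basis of $L$ and $g$ preserves the lattice $L\cap W$, then the twist is a basis of $L$.

\begin{example}\label{ex:rank2}
Let $W$ be spanned by $a=e_i$ and $b=e_{i+1}$, and put $s=\chi(a,b)$. The map $\tau$ with $\tau a=b$ and $\tau b=sb-a$ is an isometry of $W$, and $\sigma_i^{\pm1}\be$ is the twist of $\be$ by $\tau^{\pm1}$. Since $\tau^2-s\tau+1=0$, the operator
\begin{equation}\label{X}
X=\tau-\tau^{-1}=2\tau-s
\end{equation}
is skew and satisfies $X^2=s^2-4$.

Now let $r=3$, $i=1$ and $|s|>2$. A continuous twist with eigenvalues $J^{\pm1/2}$ fixes $S_{12}$, and turns $S_{13}$ and $S_{23}$ into linear combinations of $J^{1/2}$ and $J^{-1/2}$. So $2-S_{13}^2$ and $2-S_{23}^2$ have the form $c_0+c_1J+c_2J^{-1}$. This is the dependence of the monodromy traces on Jimbo's parameter in \cite[Section 4.2]{WXX}.
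\end{example}

\section{Convex bases and total positivity}\label{sec:convex}

\subsection{Convex sequences}

Given linear forms $\ell_1,\ell_2,\dots$ on $V$, we write
\[
D_k(v_1,\dots,v_k)=\det\big(\ell_a(v_b)\big)_{1\le a,b\le k}.
\]
For a sequence $(v_i)_{i\in\Z}$ and $I=(i_1<\dots<i_k)$, we call $D_k(v_I)=D_k(v_{i_1},\dots,v_{i_k})$ a \emph{minor of order $k$}. It is \emph{solid} if $I$ consists of consecutive integers.

\begin{lemma}[Fekete, see {\cite[Lemma 2.1]{Pin}}]\label{lem:Fekete}
If all solid minors of orders $1,\dots,m$ of a sequence are positive, then all its minors of these orders are positive.
\end{lemma}

For sequences that are infinite in both directions, weak inequalities are automatically strict.

\begin{lemma}\label{lem:strict}
Suppose that all minors of orders $1,\dots,r$ of $(v_i)_{i\in\Z}$ are nonnegative, and that the solid minors of order $r$ are positive. Then all these minors are positive.
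\end{lemma}

\begin{proof}
By Lemma \ref{lem:Fekete} it suffices to treat solid minors, which we do by descending induction on the order. Suppose that those of order $k+1$ are positive, and that $D_k(v_I)=0$ for $I=(i,\dots,i+k-1)$.

Map the sequence to $\R^{k+1}$ by $(\ell_1,\dots,\ell_{k+1})$, and let $z=(0,\dots,0,1)$. Then $D_k(w_1,\dots,w_k)=\det(w_1,\dots,w_k,z)$. The images of the vectors $v_I$ are independent, so $z=\sum_{j=1}^kc_jv_{i+j-1}$ in $\R^{k+1}$, with some $c_j\ne0$. For this $j$, let $I'=I\setminus\{i+j-1\}$. We get
\begin{align*}
D_k(v_{i-1},v_{I'})&=(-1)^{k-j}c_j\,D_{k+1}(v_{i-1},v_I),\\
D_k(v_{I'},v_{i+k})&=(-1)^{k-j+1}c_j\,D_{k+1}(v_I,v_{i+k}).
\end{align*}
One of these two minors is negative, a contradiction.
\end{proof}

\begin{lemma}\label{lem:spectrum}
If $\be$ is convex, then each $e_i$ is a cyclic vector for $M$, and all eigenvalues of $M$ are real and positive.
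\end{lemma}

\begin{proof}
The subsequence $(M^je_i)_{j\in\Z}$ of the helix is convex, so $e_i$ is cyclic. By Cramer's rule, any $r+1$ terms of a convex sequence satisfy a linear relation whose coefficients strictly alternate in sign. So a real linear form cannot take strictly alternating signs on $r+1$ terms.

Let $\lambda$ be an eigenvalue of $M$, and let $\varphi\neq0$ be a complex linear form with $\varphi\circ M=\lambda\varphi$. Since $e_i$ is cyclic, we may assume $\varphi(e_i)=1$. Then ${\rm Re}\,\varphi(M^je_i)={\rm Re}\,\lambda^j$. This changes sign infinitely often unless $\lambda>0$.
\end{proof}

\subsection{Invariance of convexity}

A basis $\ell=(\ell_1,\dots,\ell_r)$ of $V^*$ is an \emph{adapted frame} if
\[
\ell_k\circ M\in\lambda_k\ell_k+{\rm span}(\ell_1,\dots,\ell_{k-1}),\qquad\lambda_k>0,\quad k=1,\dots,r.
\]
An exceptional basis is \emph{$\ell$-positive} if all solid minors of its helix are positive. Applying $M$ to all arguments multiplies $D_k$ by $\lambda_1\cdots\lambda_k$. Therefore $\ell$-positivity amounts to finitely many strict inequalities.

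\begin{lemma}\label{lem:frame}
An exceptional basis is convex if and only if it is $\ell$-positive for some adapted frame $\ell$.
\end{lemma}

\begin{proof}
An $\ell$-positive basis is convex by Lemma \ref{lem:Fekete}. Conversely, let $\be$ be convex. By Lemma \ref{lem:spectrum}, the eigenvalues of $M$ on $\Lambda^mV$ are positive. By the Jordan form, as $N\to+\infty$,
\[
M^N(e_1\wedge\dots\wedge e_m)=\mu_m^NN^{d_m}\big(w_m+o(1)\big),
\]
where $\mu_m>0$, $d_m\ge0$, and $w_m\ne0$ is an eigenvector of $M$. The $w_m$ are decomposable and define a complete flag, as these conditions are closed. This flag is $M$-invariant.

Choose a basis $u_1,\dots,u_r$ with $w_m=u_{r-m+1}\wedge\dots\wedge u_r$ for all $m$, and put $w_0=1$. The dual basis $\ell$ is an adapted frame, and
\[
v_1\wedge\dots\wedge v_k\wedge w_{r-k}=D_k(v_1,\dots,v_k)\,w_r,\qquad w_r=e_1\wedge\dots\wedge e_r.
\]
For $I=(i_1<\dots<i_k)$ and large $N$, convexity shows that $e_{i_1}\wedge\dots\wedge e_{i_k}\wedge M^N(e_1\wedge\dots\wedge e_{r-k})$ is a positive multiple of $w_r$. Hence $D_k(e_I)\ge0$, with strict inequality for $k=r$. Lemma \ref{lem:strict} finishes the proof.
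\end{proof}

\begin{prop}\label{prop:inv}
Let $\ell$ be an adapted frame and $\be$ an $\ell$-positive exceptional basis.
\begin{itemize}
\item[(a)] Every continuous twist of $\be$ is $\ell$-positive.
\item[(b)] We have $\chi(e_i,e_{i+1})\ge2$ for $1\le i<r$, and every basis in $B_r\be$ is $\ell$-positive.
\item[(c)] For $2\le k\le r$, the vectors $e_1,\dots,e_k$ form a convex exceptional basis of their span.
\end{itemize}
In particular, continuous twists and mutations preserve convexity.
\end{prop}

\begin{proof}
(a) Let $\be(t)$, $0\le t\le1$, be a path of exceptional bases of $V$ starting at $\be$. The operator $M$ does not depend on $t$. The set of $t$ for which $\be(t)$ is $\ell$-positive is open. At a limit point of this set all minors are nonnegative, by Lemma \ref{lem:Fekete}, and the solid minors of order $r$ are nonzero, by Lemma \ref{lem:window}. So the set is also closed, by Lemma \ref{lem:strict}, and it is the whole interval.

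(b) We use the notation of Example \ref{ex:rank2}. By (a), $\ell_1(\exp(tX)a)>0$ for all real $t$. If $|s|<2$, then $X^2$ is a negative scalar and $\exp(tX)=-1$ for some $t$, which is impossible. So $|s|\ge2$. Let $\epsilon$ be the sign of $s$. By \eqref{X},
\[
\epsilon\tau=\frac{|s|}{2}+\frac{\epsilon}{2}X=\exp(tX).
\]
Here $t=\epsilon/2$ if $|s|=2$, and otherwise $t$ is given by $2\sinh(t\sqrt{s^2-4})=\epsilon\sqrt{s^2-4}$. It follows that $\epsilon\,\ell_1(b)>0$, so $\epsilon=1$. Thus $s\ge2$, and $\sigma_i^{\pm1}\be$ are continuous twists of $\be$. Now apply (a) and induct on the length of a braid word.

(c) Let $W$ be the span of $e_1,\dots,e_k$, and consider the helix of this basis in $(W,\chi)$. By Lemma \ref{lem:window}, any $k$ consecutive terms of it are the first $k$ vectors of a basis in $B_k\be$. By (b), its solid minors of orders $1,\dots,k$ with respect to $\ell$ are positive. By Lemma \ref{lem:Fekete}, all its minors of order $k$ are positive. Since $\dim W=k$, it is convex.
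\end{proof}

\subsection{Examples of convex bases}

\begin{example}\label{ex:p}
Let $p\in\Z[x]$ be monic of degree $r\ge2$. Assume that its roots $t_1,\dots,t_r$ are positive and, with multiplicities, invariant under $t\mapsto t^{-1}$. Then $p(0)=(-1)^r$, and the ring $L_p=\Z[x]/(p)$ has an involution with $x^*=x^{-1}$. Define a linear form $\xi$ and a bilinear form $\chi$ on it by
\[
\xi(1)=1,\qquad\xi(x^{-1})=\dots=\xi(x^{1-r})=0,\qquad\chi(v,w)=\xi(v^*w).
\]
Then $(1,x,\dots,x^{r-1})$ is an exceptional basis.

The relation $x^{-r}p=0$ gives $\xi(x^{-r})=(-1)^{r-1}$. It follows that $\xi(v)=(-1)^{r-1}\xi(x^{-r}v^*)$, as one checks for $v=1,x^{-1},\dots,x^{1-r}$. Hence $\kappa=(-1)^{r-1}x^{-r}$ and $M=x^r$, and the helix is the sequence of all powers of $x$.

Let $\ell_k(v)$ be the divided difference of $v$ at $t_1,\dots,t_k$. Then $\ell_k(xv)=t_k\ell_k(v)+\ell_{k-1}(v)$, with $\ell_0=0$. So $\ell$ is an adapted frame, and
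\[
D_k(x^i,\dots,x^{i+k-1})=(t_1\cdots t_k)^i>0.
\]
The basis is therefore $\ell$-positive, and hence convex.

For $p=(x-1)^{n+1}$ we obtain $K_0(\PP^n)$ with its Euler form, where $x=[\OO(1)]$. In this case $\ell_1$ is the rank and $\ell_2$ is the degree.
\end{example}

\begin{example}\label{ex:quadric}
Let $Q$ be a smooth quadric of odd dimension $n\ge3$. It has the full exceptional collection $(\mathcal S,\OO,\dots,\OO(n-1))$, where the spinor bundle $\mathcal S$ fits into an exact sequence $0\to\mathcal S\to\OO^{N}\to\mathcal S(1)\to0$, see \cite{Kap,Ott}. Thus
\[
K_0(Q)\otimes\R=\R[x]/(x-1)^{n+1},\qquad[\mathcal S]=\frac N{1+x},\qquad M=x^n.
\]
Let $\ell_k$ be the coefficient of $(x-1)^{k-1}$. This is an adapted frame, and solid minors containing only line bundles equal $1$. After multiplication by a power of $x$, any other solid minor becomes
\[
D_k\Big(1,\dots,x^{a-1},\frac{Nx^a}{1+x},x^a,\dots,x^{k-2}\Big)
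=(-1)^{k-1-a}\,\ell_k\Big(\frac{(-1)^aN}{1+x}\Big)=\frac N{2^k},
\]
with $0\le a\le k-1$. So this basis of $K_0(Q)$ is convex.
\end{example}

\section{The separation of orbits and the proofs of the theorems}\label{sec:proof}

In Sections \ref{sec:cone}--\ref{sec:units}, $L$ is a lattice of any rank $r\ge2$ admitting a convex exceptional basis. Let $\lambda_1,\dots,\lambda_r>0$ be the eigenvalues of $M$, with multiplicities, and let $\A=\R[M]$.

By Lemma \ref{lem:spectrum}, $\A\cong\R[x]/\prod_j(x-\lambda_j)$, which is a product of algebras of the form $\R[y]/(y^m)$. So $\exp$ is an isomorphism of Lie groups from $(\A,+)$ onto the group $\A_+$ of elements with positive eigenvalues. We write $\log$ for its inverse.

Define a linear form $\partial$ on $\A$ by
\[
\partial f(M)=\frac{f(\lambda_1)-f(\lambda_2)}{\lambda_1-\lambda_2},
\]
to be read as $f'(\lambda_1)$ if $\lambda_1=\lambda_2$. Note that $\partial1=0$ and $\partial\log M>0$. Fix a norm $|\cdot|$ on $\A$, and define the seminorm $\|\psi\|=|\psi-r^{-1}{\rm tr}\,\psi|$.

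\subsection{A cone condition for consecutive vectors}\label{sec:cone}

\begin{lemma}\label{lem:cone}
There is a constant $C$, independent of the basis, with the following property. If $a,b$ are consecutive vectors of a convex exceptional basis of $L$, then $b=\exp(\psi)a$ for some $\psi$ in the convex cone
\[
\mathcal C=\{\psi\in\A:\ \partial\psi>0,\ \ \|\psi\|\le C\,\partial\psi\}.
\]
\end{lemma}

\begin{proof}
Let $c_j$ and $h_j$ be the elementary and the complete symmetric functions of $\lambda_1,\dots,\lambda_r$, with $h_j=0$ for $j<0$. Put $q_m(x)=\sum_{j=0}^m(-1)^jc_{m-j}x^j$, so that
\[
\sum_{m\ge0}q_m(x)z^m=\frac{\prod_j(1+\lambda_jz)}{1+xz}.
\]
At $x=\lambda_l$ the right side is $\prod_{j\ne l}(1+\lambda_jz)$. Its divided difference in $x$ at $\lambda_1,\lambda_2$ is $-z\prod_{j\ge3}(1+\lambda_jz)$. Therefore
\begin{equation}\label{q}
q_0=1,\qquad q_m(M)\in\A_+\ \text{ and }\ \partial q_m(M)<0\quad\text{for }1\le m\le r-1.
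\end{equation}

Since $b$ is cyclic, we can write $a=\sum_{m=0}^{r-1}\alpha_mq_m(M)b$. We claim that all $\alpha_m$ are positive. For $0\le i\le r-1$, consider the linear form
\[
\xi_i(v)=\frac{\det(M^{i-r+1}b,\dots,M^{i-1}b,\ v)}{\det(M^{i-r+1}b,\dots,M^{i-1}b,\ M^ib)}.
\]
The Cayley--Hamilton theorem gives $\xi_i(M^jb)=h_{j-i}$ for $j\ge i-r+1$. Hence
\[
\xi_i\big(q_m(M)b\big)=\sum_{j=0}^m(-1)^jc_{m-j}h_{j-i}=(-1)^i\delta_{im},
\]
and so $\alpha_i=(-1)^i\xi_i(a)$. The sequence $\dots,M^{-2}b,M^{-1}b,a,b,Mb,\dots$ is a subsequence of the helix, and is thus convex. To put the numerator of $\xi_i(a)$ in increasing order, we move $a$ past the $i$ vectors $b,\dots,M^{i-1}b$. So $\xi_i(a)$ has sign $(-1)^i$, which proves the claim.

Write $a=\alpha\phi\,b$, where $\alpha=\sum_m\alpha_m$. Then $\phi$ lies in the simplex $\Sigma$ with vertices $q_0(M),\dots,q_{r-1}(M)$, and $\Sigma\subset\A_+$ by \eqref{q}. Put $t=1-\alpha_0/\alpha>0$. Below, $C_1,\dots,C_4$ are positive constants depending only on $\Sigma$. By \eqref{q},
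\[
|\phi-1|\le C_1t,\qquad-\partial\phi\ge C_2t.
\]
The map $\log$ is Lipschitz on the compact convex set $\Sigma$, so $\|\log\phi\|\le C_3t$. By the mean value theorem, $\partial\log\phi=\partial\phi/\zeta$ for some $\zeta$ between $\phi(\lambda_1)$ and $\phi(\lambda_2)$. If $\lambda_1=\lambda_2$, this is the chain rule. Hence $-\partial\log\phi\ge C_4t$. The lemma follows with $\psi=-\log\alpha-\log\phi$ and $C=C_3/C_4$.
\end{proof}

\subsection{The last vectors in a braid orbit}

\begin{theorem}[Dehornoy \cite{Deh}, see also \cite{DDRW}]\label{thm:Deh}
Every element of $B_r$ outside $B_{r-1}$ is represented by a word in which exactly one of the two letters $\sigma_{r-1}$ and $\sigma_{r-1}^{-1}$ occurs, possibly several times.
\end{theorem}

This is the comparison property of the Dehornoy ordering. It is often stated for $\sigma_1$, and the two forms are exchanged by the automorphism $\sigma_i\mapsto\sigma_{r-i}$.

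\begin{prop}\label{prop:rigid}
There is a finite set $F$ of isometries of $L$ such that the following holds for every convex exceptional basis $\bx$ of $L$ and every $\by\in B_r\bx$.
\begin{itemize}
\item[(a)] If $y_r=\pm x_r$, then $\by\in B_{r-1}\bx$.
\item[(b)] If $h$ is an isometry of $L$ with $hx_r=\pm y_r$, then $h\in F\cdot\langle M\rangle$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\by=\beta\bx$. If $\beta\in B_{r-1}$, then $y_r=x_r$. Otherwise, choose a word for $\beta$ as in Theorem \ref{thm:Deh} and apply it letter by letter. All intermediate bases are convex by Proposition \ref{prop:inv}.

The letters $\sigma_i^{\pm1}$ with $i<r-1$ keep the last vector. After a letter $\sigma_{r-1}$, the old last vector and the new one are consecutive in the new basis. So by Lemma \ref{lem:cone}, this letter multiplies the last vector by an element of $\exp(\mathcal C)$. Likewise, $\sigma_{r-1}^{-1}$ multiplies it by an element of $\exp(-\mathcal C)$. Only one of the two letters occurs, $\A$ is commutative, and $\mathcal C$ is closed under addition. We conclude that
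\begin{equation}\label{last}
y_r=\exp(\psi)x_r,\qquad\text{where }\psi=0\text{ if }\beta\in B_{r-1},\ \text{ and }\psi\in\mathcal C\cup(-\mathcal C)\text{ otherwise.}
\end{equation}
Since $x_r$ is cyclic, an operator commuting with $M$ is determined by its value on $x_r$. In particular, $\psi$ is determined by $y_r$.

(a) If $y_r=\pm x_r$, then $\exp\psi=\pm1$. This forces $\psi=0$, and so $\beta\in B_{r-1}$.

(b) The isometry $h$ commutes with $M$, so $h=\pm\exp\psi$. By Lemma \ref{lem:window} we may replace $(h,\by)$ by $(M^jh,M^j\by)$, which replaces $\psi$ by $\psi+j\log M$. So we may assume $0\le\partial\psi<\partial\log M$. Since $|\det h|=1$, we have ${\rm tr}\,\psi=0$. Now \eqref{last}, applied to the new $\by$, gives
\[
|\psi|=\|\psi\|\le C\,\partial\log M.
\]
Thus $h$ lies in a bounded subset of the lattice ${\rm End}(L)$, and this subset does not depend on $\bx$ or $\by$. We take for $F$ the set of isometries in it.
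\end{proof}

\subsection{Integral isometries}\label{sec:units}

\begin{lemma}\label{lem:units}
There is a free abelian group $G$ of isometries of $L$, of rank $\lfloor r/2\rfloor-\lfloor r/6\rfloor-1$, such that $G\cap\langle M\rangle=\{1\}$ and every element of $G$ is the exponential of a skew operator.
\end{lemma}

\begin{proof}
Since $M$ is an isometry, the adjoint defined by $\chi(\psi v,w)=\chi(v,\psi^*w)$ is an involution of $\A$, with $M^*=M^{-1}$. Let $\A^-=\{\psi\in\A:\psi^*=-\psi\}$ be the space of skew elements, and let $m=\lfloor r/2\rfloor$.

The elements $M^j-M^{-j}$, $1\le j\le m$, are linearly independent. Indeed, a relation among them gives a polynomial $x^m\sum_ja_j(x^j-x^{-j})$, of degree at most $2m$, divisible by the characteristic polynomial of $M$. If $r$ is odd, it vanishes for degree reasons. If $r$ is even, it is $a_m$ times the characteristic polynomial. The constant terms then give $-a_m=a_m\det M=a_m$, so it vanishes again. Hence $\dim\A^-\ge m$.

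Let $f$ run over the distinct monic irreducible factors in $\Z[x]$ of the characteristic polynomial. Put
\[
T_f(\psi)=\sum_{f(\lambda)=0}\psi(\lambda),\qquad\A^1=\bigcap_f\ker T_f.
\]
Let $f^*$ be the factor whose roots are the inverses of those of $f$. On $\A^-$ we have $T_{f^*}=-T_f$. The roots of $f$ are positive and $f(0)=\pm1$, so their product is $1$. Hence $f=f^*$ whenever $\deg f\le2$. There are thus at most $\lfloor r/6\rfloor$ pairs $\{f,f^*\}$ with $f\ne f^*$, and
\begin{equation}\label{dim}
\dim(\A^1\cap\A^-)\ge\lfloor r/2\rfloor-\lfloor r/6\rfloor.
\end{equation}

The ring $R=\Z[M]$ contains $M^{-1}$, so it is stable under $*$. We claim that the real span of the elements $\log(u^2)$, $u\in R^\times$, contains $\A^1$. Let $\mathfrak n$ be the nilradical of $R$. For $\nu\in\mathfrak n$ and $j\in\Z$, the element $1+j\nu$ is a unit, and $\log(1+j\nu)$ is a polynomial in $j$ with linear coefficient $\nu$. So the span contains $\mathfrak n\otimes\R$. The ring $R/\mathfrak n$ is an order in the product of the totally real fields $\mathbb Q[x]/(f)$, and its units lift to $R$. By Dirichlet's unit theorem, the logarithms of their squares span $\A^1/(\mathfrak n\otimes\R)$. This proves the claim.

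For $\psi=\log(u^2)$, the operator $X=\psi-\psi^*$ is skew, and $\exp X=u^2(u^*)^{-2}$ lies in $R^\times$. So $\exp X$ is an isometry of $L$. By the claim, the span of these $X$ contains $\A^1\cap\A^-$. By \eqref{dim}, we can choose $\lfloor r/2\rfloor-\lfloor r/6\rfloor-1$ of them which, together with $\log M$, are linearly independent. Their exponentials generate the required group.
\end{proof}

\subsection{The proof of Theorem \ref{mainthm}}

Let $\be$ be a convex exceptional basis of $L$, and let $L_k=\Z e_1+\dots+\Z e_k$. By Proposition \ref{prop:inv}(c), the preceding results apply to each $L_k$ with $2\le k\le r$. We denote by $M_k$ its operator \eqref{M}, by $F_k$ the finite set of Proposition \ref{prop:rigid}, and by $G_k$ the group of Lemma \ref{lem:units}. The groups $G_2$ and $G_3$ are trivial. Put
\[
\Gamma_k=G_2\times\dots\times G_{k-1},\qquad\text{so that}\quad\Gamma_2=\{1\},\quad\Gamma_r\cong\Z^{\delta_r}.
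\]
We attach an exceptional basis of $L_k$ to each element of $\Gamma_k$ by the recursion
\begin{equation}\label{bases}
\bb_2(1)=(e_1,e_2),\qquad\bb_k(\gamma,g)=\big(g\,\bb_{k-1}(\gamma),\ e_k\big)\quad\text{for }\gamma\in\Gamma_{k-1},\ g\in G_{k-1}.
\end{equation}
Each of these bases is obtained from $(e_1,\dots,e_k)$ by successive continuous twists of the first $2,3,\dots,k-1$ vectors. So it is convex by Proposition \ref{prop:inv}.

\begin{prop}\label{prop:fibres}
For $2\le k\le r$ there is a number $N_k$ such that at most $N_k$ elements of $\Gamma_k$ are sent by $\bb_k$ into any one equivalence class of exceptional bases of $L_k$.
\end{prop}

\begin{proof}
We argue by induction, starting with $N_2=1$. Let $k\ge3$, and let $\Omega\subset\Gamma_k$ be the preimage of a class. We may assume that $\Omega$ is nonempty, and we fix $\bx\in\bb_k(\Omega)$.

For each $(\gamma,g)\in\Omega$, there are an isometry $h$ of $L_k$ and a basis $\by\in B_k\bx$ such that $h\,\bb_k(\gamma,g)$ equals $\by$ up to signs. Both $\bx$ and $\bb_k(\gamma,g)$ end with $e_k$, so $hx_k=\pm y_k$. By Proposition \ref{prop:rigid}(b) and Lemma \ref{lem:window}, we may take $h\in F_k$. Let $\Omega_h$ be the set of elements of $\Omega$ for which a given $h\in F_k$ can be used.

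Take $(\gamma,g)$ and $(\gamma',g')$ in $\Omega_h$, with corresponding bases $\by$ and $\by'$. These two bases are convex, lie in one braid orbit, and both end with $\pm he_k$. By Proposition \ref{prop:rigid}(a), $\by'\in B_{k-1}\by$. Applying $h^{-1}$ and deleting the last vector, we get
\begin{equation}\label{descent}
g^{-1}g'\,\bb_{k-1}(\gamma')\in B_{k-1}\,\bb_{k-1}(\gamma)\quad\text{up to signs.}
\end{equation}
So $\bb_{k-1}(\gamma')$ and $\bb_{k-1}(\gamma)$ are equivalent. By induction, $\gamma$ takes at most $N_{k-1}$ values on $\Omega_h$.

Suppose in addition that $\gamma'=\gamma$. Then \eqref{descent} and Proposition \ref{prop:rigid}(b) for $L_{k-1}$ give $g^{-1}g'\in F_{k-1}\langle M_{k-1}\rangle$. Each coset of $\langle M_{k-1}\rangle$ contains at most one element of $G_{k-1}$. So for a fixed $\gamma$, there are at most $|F_{k-1}|$ values of $g$. We may therefore take $N_k=|F_k|\,|F_{k-1}|\,N_{k-1}$.
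\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Choose a basis of each $G_k$. For an integer $T\ge1$, consider the $(2T+1)^{\delta_r}$ elements of $\Gamma_r$ whose coordinates are at most $T$ in absolute value. By \eqref{bases}, the Gram matrices of the corresponding bases have entries at most $K^T$ in absolute value, for a constant $K>1$. These bases are convex. By Proposition \ref{prop:fibres}, they represent at least $(2T+1)^{\delta_r}/N_r$ classes. Taking $T=\lfloor\log H/\log K\rfloor$ gives the estimate. Finally, each summand of $\delta_r$ is at least $1$, so $\delta_r\ge r-4$.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:Pn} and \ref{thm:disc}}

\begin{proof}[Proof of Theorem \ref{thm:Pn}]
Apply Theorem \ref{mainthm} to Example \ref{ex:p} with $p=(x-1)^{n+1}$. This gives infinitely many classes for $n\ge4$. The case $n=1$ of the conjecture is immediate, since $S_{12}=\pm2$, and the cases $n=2,3$ are in \cite{Rud,Nog}.

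By Proposition \ref{prop:inv}, the bases \eqref{bases} and all their mutations are $\ell$-positive for the frame of Example \ref{ex:p}. The minors of order one are the ranks. Positivity of the minors of order two says that the slopes $\ell_2/\ell_1$ strictly increase.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Write $r=2m+\epsilon$ with $\epsilon\in\{0,1\}$, and choose distinct integers $a_1,\dots,a_m\ge3$. The polynomial
\[
p=(x-1)^\epsilon\prod_{j=1}^m(x^2-a_jx+1)
\]
satisfies the assumptions of Example \ref{ex:p}, and its roots $t_1,\dots,t_r$ are distinct. The Gram matrix of every exceptional basis of $L_p$ satisfies
\[
\det(xS-S^T)=\det(x-\kappa)=\prod_{j=1}^r\big(x-(-1)^{r-1}t_j^{-r}\big)=:P(x).
\]
The roots of $P$ are distinct, and different sets $\{a_j\}$ give different polynomials $P$. By Theorem \ref{mainthm}, these Gram matrices form infinitely many orbits under $\{\pm1\}^r\rtimes B_r$.
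\end{proof}

\end{document}
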